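\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\def\s{\mathbb{S}}
\def\r{\mathbb{R}}
\def\Ric{\operatorname{Ric}}
\def\Area{\operatorname{Area}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stable CMC surfaces in pinched three-manifolds]{Compact stable constant mean curvature surfaces in pinched three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study compact stable constant mean curvature surfaces, and more generally those of index one, in a simply connected $3$-manifold with sectional curvature in $[\delta,1]$. No symmetry is assumed. Their genus is at most $2$ if $\delta\geq 1/4$ and at most $1$ if $\delta\geq 3/10$, and they are embedded spheres if $\delta\geq 3/5$. In the last case all the isoperimetric regions are balls. For every $\delta<1/3$ we construct such a manifold containing a stable minimal torus, so quarter pinching does not force the surfaces to be spheres.
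\end{abstract}

\maketitle

\section{Introduction}
Consider a compact orientable surface $\Sigma$ and an immersion $\Phi:\Sigma\to M$ with constant mean curvature $H$ into an oriented Riemannian $3$-manifold. Write $N$ for a unit normal field and $\sigma$ for the second fundamental form, whose trace is $2H$. The second variation of the area is governed by the Jacobi operator and its quadratic form,
\[
L=\Delta+q,\qquad q=|\sigma|^2+\Ric(N),\qquad Q(f)=\int_\Sigma\{|\nabla f|^2-qf^2\}\,dA .
\]
The immersion is \emph{stable} when $Q(f)\geq0$ for all $f$ with $\int_\Sigma f\,dA=0$. Its \emph{index} is the number of negative eigenvalues of $Q$ on the whole of $C^\infty(\Sigma)$. A stable surface has index at most one. Boundaries of isoperimetric regions are stable, and one-parameter min-max theory produces surfaces of index at most one, so one wants to know which topological types these surfaces can have.

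In the simply connected space forms the stable surfaces are geodesic spheres, by the theorem of Barbosa, do Carmo and Eschenburg \cite{BCE}. In the real projective space there are also flat tori (Ritor\'e and Ros \cite{RR}). When the Ricci curvature is nonnegative the genus is at most $3$ (Ros \cite{R1}). Schoen conjectured that index one minimal surfaces have genus at most $2$ in positive Ricci curvature (see \cite{Ne}), but Ros \cite{R2} found one of genus $3$ in a positively curved projective space.

The known theorems which force the genus to be zero use some special structure of $M$. Torralbo and Urbano \cite{TU} proved that in the Berger spheres $\s^3_\alpha$ with $1/3<\alpha<1$ every compact stable surface is a sphere. They also discovered stable tori for $\alpha\leq1/3$, so positive curvature and simple connectivity are not enough. Espinar and Mira \cite{EM} have recently proved that the compact stable surfaces of the Heisenberg group are spheres. Without homogeneity, the closest result is due to Souam \cite{S}: in a \emph{conformally flat} $3$-sphere with positive Ricci curvature the isoperimetric regions are balls, which is a special case of a conjecture of Ros.

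Here we show that curvature bounds alone suffice. Our main result (Theorem \ref{thm:pinched}) is the following.
\begin{quote}
\emph{Let $M$ be a complete simply connected $3$-manifold with sectional curvature in $[\delta,1]$. A compact orientable constant mean curvature surface of index at most one immersed in $M$ has genus at most $2$ if $\delta\geq1/4$, has genus at most $1$ if $\delta\geq3/10$, and is an embedded sphere if $\delta\geq3/5$.}
\end{quote}
In particular Schoen's bound holds in all quarter pinched $3$-spheres. We are not aware of an earlier explicit pinching theorem of this kind. It is a consequence of Theorem \ref{thm:general}, which is valid in any $3$-manifold of bounded geometry and gives there an explicit value of $|H|$ beyond which these surfaces are embedded spheres. Theorem \ref{thm:hadamard} deals with Cartan--Hadamard manifolds.

The Berger sphere $\s^3_{1/3}$ is only $1/9$-pinched, and this might suggest that quarter pinching rules out tori. It does not. Proposition \ref{prop:tori} gives stable minimal tori in $\delta$-pinched $3$-spheres for every $\delta<1/3$. So our genus bound is optimal for $3/10\leq\delta<1/3$. We do not determine the best pinching constant for the sphere theorem; our results place it between $1/3$ and $3/5$.

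The main ingredient is Theorem \ref{thm:eigenvalue}, which bounds the first eigenvalue of every conformal metric on a surface in terms of its Willmore energy. In the round sphere this is the inequality of Li and Yau \cite{LY}. Its use for Jacobi operators goes back to El Soufi and Ilias \cite{EI} and is the basis of \cite{S}. For ambient spaces of variable curvature there are related inequalities in small balls (Heintze \cite{He}) and in negative curvature (Niu and Xu \cite{NX}). Our surfaces may spread over the whole of $M$, and then the balancing argument of Hersch \cite{H} can fail, because $M$ has no antipodal map. The new point is that such a failure improves the monotonicity formula by a definite amount, and this compensates for it. We then compare the Willmore energy with the bound of Yang and Yau \cite{YY}, as in \cite{RR} and \cite{TU}.

The last section applies these results to the isoperimetric problem and to minimal surfaces of least area.

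\section{Manifolds with curvature bounded above}
In Sections 2, 3 and 4, $M$ is a complete Riemannian manifold, of any dimension, such that
\begin{equation}\label{eq:hyp}
\text{sectional curvature}\leq1\qquad\text{and}\qquad\text{injectivity radius}\geq\pi .
\end{equation}
Every complete simply connected manifold with sectional curvature in $[1/4,1]$ satisfies \eqref{eq:hyp}. This is Klingenberg's estimate, in the form proved in \cite{CG,KS}.

Let $d$ be the distance of $M$ and $B_p$ the open ball of radius $\pi$ centered at $p$. For $x\in B_p$ we put
\[
u_p(x)=\cos d(p,x),\qquad V_p(x)=\frac{\sin d(p,x)}{d(p,x)}\,\exp_p^{-1}(x)\in T_pM,
\]
with $V_p(p)=0$. For $x\notin B_p$ we put $u_p(x)=-1$ and $V_p(x)=0$. Then $\Psi_p=(V_p,u_p)$ maps $M$ into the unit sphere $\s_p$ of $T_pM\times\r$.

\begin{proposition}\label{prop:maps}~
\begin{enumerate}
\item The function $(p,x)\mapsto u_p(x)$ is symmetric and of class $C^1$, and its gradient with respect to $p$ is $V_p(x)$.
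\item On $B_p$ the function $u_p$ is smooth, $|\bar\nabla u_p|^2=1-u_p^2$ and $\bar\nabla^2u_p\leq-u_p\langle\,,\rangle$, where $\bar\nabla$ is the connection of $M$.
\item The map $\Psi_p:M\to\s_p$ is $1$-Lipschitz.
\end{enumerate}
\end{proposition}

\begin{proof}
On the open set $\{d<\pi\}\subset M\times M$ the function $\cos d$ is smooth, and its gradient in $p$ is $V_p(x)$ by the first variation formula. Its gradient in each variable has length $\sin d$, which tends to $0$ as $d\to\pi$. If $d(p,x)\geq\pi$, then
\[
0\leq u_{p'}(x')+1\leq\tfrac12\bigl(d(p,p')+d(x,x')\bigr)^2,
\]
so the differential exists and vanishes at $(p,x)$. This gives (1).

Assertion (2) is the Hessian comparison theorem. On $B_p$, the map $\Psi_p$ is $\exp_p^{-1}$ followed by the exponential map of $\s_p$ at $(0,1)$, so $|d\Psi_p|\leq1$ by Rauch's theorem. As $\Psi_p$ is continuous on $M$ and constant outside $B_p$, it does not increase the length of any curve. This proves (3).
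\end{proof}

For $0<a<1$ we will use the conformal transformation
\[
G_a:\s_p\to\s_p,\qquad G_a(y,t)=\frac{(\sqrt{1-a^2}\,y,\;t-a)}{1-at},
\]
which multiplies lengths at $(y,t)$ by
\[
\rho_a(t)=\frac{\sqrt{1-a^2}}{1-at}.
\]

\section{Surfaces and their Willmore energy}
Let $\Phi:\Sigma\to M$ be an immersion of a compact surface without boundary, with mean curvature vector $\vec H$. We define
\[
W=\int_\Sigma(1+|\vec H|^2)\,dA .
\]
We regard $u_p$, $V_p$ and $\Psi_p$ as maps on $\Sigma$ by composing with $\Phi$, and we write $\Sigma_p=\Phi^{-1}(B_p)$.

The first two assertions below are the variable curvature form of the estimates in \cite{LY}. The third is the refinement that we need.

\begin{proposition}\label{prop:willmore}
Let $p\in M$.
\begin{enumerate}
\item For $0<a<1$ we have $\int_{\Sigma_p}\rho_a(u_p)^2\,dA\leq W$.
\item If $p$ has $k$ preimages under $\Phi$, then $W\geq4\pi k$.
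\item If $p\in\Phi(\Sigma)$, then $\int_\Sigma(1+u_p)(1+|\vec H|^2)\,dA\geq4\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $u=u_p$, and let $\nabla^\perp u$ be the component of $\bar\nabla u$ normal to $\Sigma$. By Proposition \ref{prop:maps}, on $\Sigma_p$ we have
\begin{equation}\label{eq:laplacian}
\Delta u\leq-2u+2\langle\vec H,\nabla^\perp u\rangle,\qquad|\nabla u|^2+|\nabla^\perp u|^2=1-u^2 .
\end{equation}

Let $\xi$ be a smooth function on $[-1,1]$ with $\xi\geq0$ and $\xi'>0$. Let $\eta$ be the function which is $0$ up to $-1+\varepsilon$, is $1$ from $-1+2\varepsilon$ on, and is linear in between. The Lipschitz vector field $\eta(u)\xi(u)\nabla u$ has compact support in $\Sigma_p$, so its divergence has integral zero. The term $\eta'\xi|\nabla u|^2$ is supported in $\{-1<u<-1+2\varepsilon\}$, where $|\nabla u|^2\leq4\varepsilon$. Hence it is uniformly bounded and its integral tends to $0$ with $\varepsilon$. Using \eqref{eq:laplacian} and letting $\varepsilon\to0$,
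\[
\int_{\Sigma_p}\bigl\{2u\xi-(1-u^2)\xi'+\xi'|\nabla^\perp u|^2-2\xi\langle\vec H,\nabla^\perp u\rangle\bigr\}\,dA\leq0 .
\]
Completing the square we get
\begin{equation}\label{eq:xi}
\int_{\Sigma_p}\bigl\{2u\xi-(1-u^2)\xi'\bigr\}\,dA\leq\int_{\Sigma_p}\frac{\xi^2}{\xi'}\,|\vec H|^2\,dA .
\end{equation}

We choose
\[
\xi(t)=\frac{a}{1-at}-b,\qquad0\leq b\leq\frac{a}{1+a}.
\]
This function is nonnegative on $[-1,1]$, and
\[
2t\xi-(1-t^2)\xi'=\rho_a(t)^2-1-2bt,\qquad\frac{\xi^2}{\xi'}=\Bigl(1-\frac ba(1-at)\Bigr)^2 .
\]
For $b=0$, inequality \eqref{eq:xi} gives (1). For $b=a/(1+a)$ we have
\[
\frac{\xi^2}{\xi'}=\frac{a^2(1+t)^2}{(1+a)^2}\leq1+t,
\]
and \eqref{eq:xi} gives
\begin{equation}\label{eq:refined}
\int_{\Sigma_p}\rho_a(u)^2\,dA\leq\int_{\Sigma_p}\Bigl\{1+\frac{2a}{1+a}\,u+(1+u)|\vec H|^2\Bigr\}\,dA .
\end{equation}

Now we let $a\to1$. Around a preimage of $p$, take normal coordinates $y$ on $\Sigma$, so that $1-u=|y|^2/2+o(|y|^2)$. Put $a=1-\varepsilon^2/2$ and $y=\varepsilon z$. As $\varepsilon\to0$, the density of $\rho_a(u)^2dA$ in the variable $z$ converges pointwise to $4(1+|z|^2)^{-2}$, whose integral over $\r^2$ is $4\pi$. By Fatou's lemma,
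\[
\liminf_{a\to1}\int_{\Sigma_p}\rho_a(u)^2\,dA\geq4\pi k .
\]
Together with (1) this proves (2), and together with \eqref{eq:refined} it proves (3).
\end{proof}

\section{The first eigenvalue of a conformal metric}
Let $\Sigma$ be connected. For a metric $\tilde g$ on $\Sigma$ we write $\lambda_1(\tilde g)$ for the first non-null eigenvalue of its Laplacian, and
\[
\Lambda(\tilde g)=\lambda_1(\tilde g)\Area(\tilde g).
\]
Recall that $W\geq4\pi$ by Proposition \ref{prop:willmore}.

\begin{theorem}\label{thm:eigenvalue}
Let $\Phi:\Sigma\to M$ be an immersion of a compact connected surface into a complete manifold satisfying \eqref{eq:hyp}. Then every metric $\tilde g$ conformal to the induced one satisfies
\begin{equation}\label{eq:eigenvalue}
\Lambda(\tilde g)\leq\frac{W^3}{4\pi(W-2\pi)} .
\end{equation}
If $\Phi(\Sigma)$ lies in an open ball of radius $\pi/2$, then $\Lambda(\tilde g)\leq2W$.
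\end{theorem}

\begin{proof}
Let $\mu$ be the area measure of $\tilde g$, normalized to have mass one. The Dirichlet energy is conformally invariant, so any Lipschitz map $F$ from $\Sigma$ into a Euclidean space satisfies
\begin{equation}\label{eq:poincare}
\Lambda(\tilde g)\int_\Sigma|F|^2\,d\mu\leq\int_\Sigma|\nabla F|^2\,dA\qquad\text{whenever}\quad\int_\Sigma F\,d\mu=0 .
\end{equation}
The function $p\mapsto\int_\Sigma u_p\,d\mu$ is of class $C^1$ and takes its least possible value $-1$ outside a compact set. So it has a maximum, which we call $-c$. We distinguish two cases.

\medskip
\emph{First case: $c<0$.} This includes the surfaces lying in an open ball of radius $\pi/2$. We adapt the variational definition of the conformal barycenter \cite{DE}, and consider on $M\times[0,1[$ the $C^1$ function
\[
E(p,a)=\int_\Sigma\log\frac{1-au_p}{\sqrt{1-a^2}}\,d\mu .
\]
We claim that $E$ has a negative minimum. We have $E(p,0)=0$ and $\partial_aE(p,0)=-\int_\Sigma u_p\,d\mu$, so $E$ takes negative values. Also $E(p,a)\geq0$ when $\Sigma_p$ is empty, which is the case for $p$ outside a compact set. Finally, choose $r<\pi/2$ so small that the preimage of any ball of radius $r$ has $\mu$-measure at most $1/4$. Then, for all $p$,
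\[
E(p,a)\geq\tfrac14\log(1-a)+\log(1-\cos r)-\tfrac12\log(1-a^2),
\]
and the right hand side tends to $+\infty$ as $a\to1$. This proves the claim.

At a minimum point $(p,a)$ we have $0<a<1$. By Proposition \ref{prop:maps}(1), the vanishing of the derivatives of $E$ means that
\[
\int_\Sigma\frac{V_p}{1-au_p}\,d\mu=0,\qquad\int_\Sigma\frac{u_p-a}{1-au_p}\,d\mu=0 .
\]
So $F=G_a\circ\Psi_p$ has mean value zero, and $|F|=1$. By Proposition \ref{prop:maps}(3), $|\nabla F|^2\leq2\rho_a(u_p)^2$ on $\Sigma_p$. On the rest of $\Sigma$ the map $F$ is constant, so $\nabla F=0$ almost everywhere there. From \eqref{eq:poincare} and Proposition \ref{prop:willmore}(1) we obtain $\Lambda(\tilde g)\leq2W$. This implies \eqref{eq:eigenvalue}, because
\[
W^2-8\pi(W-2\pi)=(W-4\pi)^2\geq0 .
\]

\medskip
\emph{Second case: $c\geq0$.} Let $p$ be a point where the maximum $-c$ is attained. The gradient vanishes there, that is, $\int_\Sigma V_p\,d\mu=0$. So $F=(V_p,u_p+c)$ has mean value zero. Moreover $\int_\Sigma|F|^2d\mu=1-c^2$ and $|\nabla F|^2\leq2$ almost everywhere. Hence
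\begin{equation}\label{eq:loss}
(1-c^2)\,\Lambda(\tilde g)\leq2\Area(\Sigma)\leq2W .
\end{equation}

To bound $c$, we use that $\int_\Sigma u_{\Phi(x)}\,d\mu\leq-c$ for \emph{every} $x\in\Sigma$. We integrate this inequality in $x$ with respect to $(1+|\vec H|^2)\,dA$. The symmetry of $u$ and Fubini's theorem give
\[
\int_\Sigma\Bigl(\int_\Sigma u_{\Phi(y)}\,(1+|\vec H|^2)\,dA\Bigr)d\mu(y)\leq-cW .
\]
So the inner integral is at most $-cW$ for some $y\in\Sigma$. Proposition \ref{prop:willmore}(3), applied at the point $\Phi(y)$, now gives
\[
4\pi\leq(1-c)W .
\]
The function $s(2-s)$ is increasing on $[0,1]$. Therefore
\[
1-c^2=(1-c)\bigl(2-(1-c)\bigr)\geq\frac{4\pi}W\Bigl(2-\frac{4\pi}W\Bigr)=\frac{8\pi(W-2\pi)}{W^2},
\]
and \eqref{eq:eigenvalue} follows from \eqref{eq:loss}.
\end{proof}

\begin{remark}
The geodesic spheres of the unit $3$-sphere give equality in \eqref{eq:eigenvalue}. In the unit sphere $u_{-p}=-u_p$, so $c\leq0$ and the proof gives the bound $2W$ of \cite{LY}. Positive values of $c$ occur as soon as the ambient sphere has radius greater than $1$.
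\end{remark}

\section{Examples of stable constant mean curvature tori}
The following examples show that the sphere theorem needs more than quarter pinching.

\begin{proposition}\label{prop:tori}
For each $\delta\in\,]0,1/3[$ there is a smooth metric on $\s^3$, with sectional curvature in $[\delta,1]$, which admits an embedded minimal torus that is stable and has index one and nullity zero.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$. Choose a smooth function $k:[\sqrt\delta,\infty[\,\to[\delta,1]$ which equals $\delta$ near $\sqrt\delta$ and equals $1$ on $[\sqrt\delta+\varepsilon,\infty[$. Let $x(r)$ be the solution of
\[
x'=-x^2-k(x)
\]
which coincides with $\cot r$ for small $r>0$. It decreases, and reaches $\sqrt\delta$ at some $r=\ell$. Define positive functions $f$ and $h$ on $]0,\ell]$ by
\[
\frac{f'}f=x,\qquad\frac{h'}h=-\frac\delta x,\qquad f(r)=\sin r\ \text{ for small }r,\qquad h(\ell)=f(\ell)=:R .
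\]
For small $r$, the function $h$ is a multiple of $\cos^\delta r$. So
\[
dr^2+f(r)^2d\varphi^2+h(r)^2d\psi^2,\qquad\varphi,\psi\in\r/2\pi\mathbb Z,
\]
is a smooth metric on a solid torus. Its curvature operator is diagonal in the coordinate frame, with eigenvalues
\[
-\frac{f''}f=k,\qquad-\frac{f'h'}{fh}=\delta,\qquad-\frac{h''}h=\delta+\frac\delta{x^2}(k-\delta).
\]
As $x^2\geq\delta$, the three of them lie in $[\delta,1]$, and so do all the sectional curvatures.

Near $r=\ell$ we have $k=\delta$. There the metric has constant curvature $\delta$, and
\[
f=\sqrt2R\sin\bigl(\tfrac\pi4+\sqrt\delta(r-\ell)\bigr),\qquad h=\sqrt2R\cos\bigl(\tfrac\pi4+\sqrt\delta(r-\ell)\bigr).
\]
Therefore the rules $f(2\ell-r)=h(r)$ and $h(2\ell-r)=f(r)$ extend the metric smoothly to $0\leq r\leq2\ell$. This glues two copies of the solid torus, interchanging meridians and parallels, and gives a metric on $\s^3$ with the same curvature bounds.

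The torus $\{r=\ell\}$ is isometric to $\s^1(R)\times\s^1(R)$ and has principal curvatures $\pm\sqrt\delta$. So it is minimal, its Jacobi operator is $\Delta+4\delta$, and the first non-null eigenvalue of its Laplacian is $R^{-2}$.

While $x\geq\sqrt\delta+\varepsilon$ we have $f=\sin r=(1+x^2)^{-1/2}\leq(1+\delta)^{-1/2}$. After that, $\log f$ increases by
\[
\int_{\sqrt\delta}^{\sqrt\delta+\varepsilon}\frac{x\,dx}{x^2+k(x)}\leq\frac\varepsilon{\sqrt\delta}.
\]
Hence $R^{-2}\geq(1+\delta)e^{-2\varepsilon/\sqrt\delta}$. Since $\delta<1/3$, this is greater than $4\delta$ when $\varepsilon$ is small. Then $Q$ is positive definite on the functions with mean value zero and negative on the constants, which proves the result.
\end{proof}

\begin{remark}
The nearby tori $\{r=\text{constant}\}$ have constant mean curvature and are also stable. Moreover, as the minimal torus has nullity zero, it persists under all small smooth perturbations of the metric.
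\end{remark}

\section{Stability of compact surfaces}
From now on $M$ is an oriented $3$-manifold. We will use the following classical bound. The integer part comes from Brill--Noether theory; see for instance \cite[Section 6]{TU}.

\begin{theorem}[\cite{H,YY}]\label{thm:YY}
Any metric $\tilde g$ on a compact connected orientable surface of genus $g$ satisfies $\Lambda(\tilde g)\leq8\pi[(g+3)/2]$, where $[\,\cdot\,]$ denotes the integer part.
\end{theorem}

Let $\Phi:\Sigma\to M$ be a constant mean curvature immersion of a compact orientable surface, with index at most one. Suppose that $\Ric\geq2\delta$ for some real number $\delta$ with $H^2+\delta>0$. Then
\[
q\geq2(H^2+\delta)>0 .
\]
So $Q$ is negative on the locally constant functions, and $\Sigma$ is connected. Let $\tilde g$ be $q$ times the induced metric, and let
\[
m=\int_\Sigma q\,dA=\Area(\tilde g).
\]
If $\int_\Sigma qf\,dA=0$, then $f$ is $Q$-orthogonal to the constants, so the index hypothesis implies $Q(f)\geq0$. This says that $\lambda_1(\tilde g)\geq1$, that is,
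\begin{equation}\label{eq:m-upper}
m\leq\Lambda(\tilde g).
\end{equation}

Let $K$ be the Gauss curvature of $\Sigma$ and $\{e_1,e_2\}$ an orthonormal tangent frame. The Gauss equation gives
\[
q=4H^2-2K+\Ric(e_1)+\Ric(e_2).
\]
So, by the Gauss--Bonnet theorem,
\begin{equation}\label{eq:m-lower}
m\geq4(H^2+\delta)\Area(\Sigma)+8\pi(g-1),
\end{equation}
where $g$ is the genus of $\Sigma$. Comparing with \eqref{eq:m-upper} and Theorem \ref{thm:YY}, we recover the known facts (see \cite{RR,R1}) that $g\leq3$ and
\begin{equation}\label{eq:area}
(H^2+\delta)\Area(\Sigma)\leq
\begin{cases}
4\pi&\text{if }g=0,1,\\
2\pi&\text{if }g=2,3.
\end{cases}
\end{equation}
For $g=2,3$ we can use \eqref{eq:area} to estimate the last term of \eqref{eq:m-lower} from below. Thus
\begin{equation}\label{eq:m-genus}
m\geq4g\,(H^2+\delta)\Area(\Sigma)\qquad\text{for }g=1,2,3 .
\end{equation}

\begin{theorem}\label{thm:general}
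Let $M$ be a complete oriented $3$-manifold with sectional curvature at most $1$, injectivity radius at least $\pi$ and $\Ric\geq2\delta$, where $\delta\in\r$. Let $\Phi:\Sigma\to M$ be an immersion of a compact orientable surface with constant mean curvature $H$ and index at most one, and put
\[
\theta=\frac{H^2+\delta}{H^2+1}.
\]
\begin{enumerate}
\item If $\theta\geq1/4$, the genus of $\Sigma$ is at most $2$.
\item If $\theta\geq3/10$, then $\Sigma$ is a sphere or a torus.
\item If $\theta\geq3/5$, then $\Sigma$ is an embedded sphere.
\end{enumerate}
\end{theorem}

\begin{proof}
The curvature bounds force $\delta\leq1$, so $\delta\leq\theta\leq1$. In all three cases $H^2+\delta>0$, and
\[
(H^2+\delta)\Area(\Sigma)=\theta W .
\]
Suppose that $g\geq1$. From \eqref{eq:m-genus}, \eqref{eq:m-upper} and Theorem \ref{thm:eigenvalue},
\begin{equation}\label{eq:key}
16\pi g\,\theta\leq\frac{W^2}{W-2\pi}.
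\end{equation}
The right hand side is an increasing function of $W$ on $[4\pi,\infty[$.

If $g=2$ or $3$, then \eqref{eq:area} gives $4\pi\leq W\leq2\pi/\theta$. So $\theta\leq1/2$, and \eqref{eq:key} implies
\[
8g\,\theta^2(1-\theta)\leq1 .
\]
The left hand side is increasing in $\theta$ on $[0,1/2]$. It equals $9/8$ for $g=3$ and $\theta=1/4$, and it equals $126/125$ for $g=2$ and $\theta=3/10$. This proves (1) and (2).

If $g=1$, then \eqref{eq:area} gives $4\pi\leq W\leq4\pi/\theta$, and \eqref{eq:key} implies
\[
2\theta^2(2-\theta)\leq1 .
\]
The left hand side is increasing on $[0,1]$ and equals $126/125$ at $\theta=3/5$. So $\Sigma$ is a sphere when $\theta\geq3/5$. In that case \eqref{eq:area} gives $W\leq4\pi/\theta<8\pi$, and $\Phi$ is injective by Proposition \ref{prop:willmore}(2). This proves (3).
\end{proof}

As $\theta\geq\delta$, Klingenberg's estimate (see Section 2) turns Theorem \ref{thm:general} into the result announced in the introduction, with no restriction on $H$.

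\begin{theorem}\label{thm:pinched}
Let $M$ be a complete simply connected $3$-manifold with sectional curvature in $[\delta,1]$. Let $\Sigma$ be a compact orientable constant mean curvature surface immersed in $M$ which is stable or, more generally, has index at most one.
\begin{enumerate}
\item If $\delta\geq1/4$, the genus of $\Sigma$ is at most $2$.
\item If $\delta\geq3/10$, then $\Sigma$ is a sphere or a torus.
\item If $\delta\geq3/5$, then $\Sigma$ is an embedded sphere.
\end{enumerate}
\end{theorem}

\begin{remark}
Simple connectivity is necessary in (3), as the stable tori of the real projective space show \cite{RR}. By Proposition \ref{prop:tori}, tori do occur in (2) for every $\delta<1/3$. We do not know whether the bound $\Lambda(\tilde g)\leq2W$ holds for all surfaces of a pinched sphere. If it did, the same proof would give (2) for $\delta>1/4$ and (3) for $\delta>1/2$.
\end{remark}

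\begin{remark}
Theorem \ref{thm:general} can be rescaled. Suppose that $M$ is complete and oriented, with sectional curvature at most $\kappa>0$, injectivity radius at least $\pi/\sqrt\kappa$ and $\Ric\geq2\delta$. Then every compact orientable constant mean curvature surface of index at most one with
\[
H^2\geq\frac{3\kappa-5\delta}2
\]
is an embedded sphere. Such constants $\kappa$ and $\delta$ exist for every compact or homogeneous $3$-manifold.
\end{remark}

In nonpositive curvature only the first case in the proof of Theorem \ref{thm:eigenvalue} is needed, and the constants improve.

\begin{theorem}\label{thm:hadamard}
Let $M$ be a complete simply connected $3$-manifold with nonpositive sectional curvature and $\Ric\geq-2$. Let $\Sigma$ be a compact orientable surface immersed in $M$ with constant mean curvature $H$ and index at most one. If $H^2>4/3$, then $\Sigma$ is a sphere or a torus. If $H^2>2$, then $\Sigma$ is an embedded sphere.
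\end{theorem}

\begin{proof}
Let $A=\Area(\Sigma)$, and multiply the metric of $M$ by $\varepsilon^2$. The new metric satisfies \eqref{eq:hyp}, the conformal class of $\Sigma$ does not change, and $W$ becomes $(H^2+\varepsilon^2)A$. For small $\varepsilon$ the surface lies in an open ball of radius $\pi/2$. We apply Theorem \ref{thm:eigenvalue} and Proposition \ref{prop:willmore}(2), and let $\varepsilon\to0$. With \eqref{eq:m-upper} this gives
\[
m\leq2H^2A,\qquad4\pi k\leq H^2A,
\]
where $k$ is the maximum multiplicity of the immersion.

If $g\geq1$, then \eqref{eq:m-genus} with $\delta=-1$ gives $2g(H^2-1)\leq H^2$. So $H^2\leq4/3$ when $g\geq2$, and $H^2\leq2$ when $g=1$. Finally, if $H^2>2$, then \eqref{eq:area} gives $H^2A\leq4\pi H^2/(H^2-1)<8\pi$, and hence $k=1$.
\end{proof}

\section{The isoperimetric problem}
In a compact $3$-manifold $M$, for each volume between $0$ and that of $M$ there is a region of that volume with least boundary area. Its boundary is a smooth, embedded, stable constant mean curvature surface (see \cite{R3}). A complete simply connected $3$-manifold with positively pinched curvature is diffeomorphic to $\s^3$ \cite{Ha}, and by Alexander's theorem a smoothly embedded sphere divides $\s^3$ into two balls. So Theorem \ref{thm:pinched} determines the topology of the solutions.
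\begin{quote}
\emph{Let $M$ be a complete simply connected $3$-manifold with sectional curvature in $[\delta,1]$. If $\delta\geq3/10$, every isoperimetric region of $M$ is bounded by a sphere or a torus. If $\delta\geq3/5$, every isoperimetric region of $M$ is diffeomorphic to a ball.}
\end{quote}

This applies to homogeneous $3$-spheres with three-dimensional isometry group, which the methods of \cite{TU} do not treat. Meeks, Mira, P\'erez and Ros \cite{MMPR} proved that a homogeneous $3$-sphere contains, up to isometries, exactly one immersed sphere of each constant mean curvature. Hence:
\begin{quote}
\emph{In a homogeneous $3$-sphere with sectional curvature in $[3/5,1]$, every compact orientable stable constant mean curvature surface, and in particular the boundary of every isoperimetric region, belongs to this one-parameter family of spheres.}
\end{quote}
Within the Berger family itself, the classification in \cite{TU} covers a larger range of parameters $\alpha<1$.

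There is a similar consequence for minimal surfaces. In a $3$-sphere with positive Ricci curvature, Zhou \cite{Z} proved that the Almgren--Pitts width is the area of an embedded orientable minimal surface of index one, and that this surface has the least area among the compact embedded minimal surfaces. Theorem \ref{thm:pinched} then gives:
\begin{quote}
\emph{In a $3$-sphere with sectional curvature in $[3/5,1]$, the Almgren--Pitts width and the least area of a compact embedded minimal surface are attained by an embedded minimal sphere.}
\end{quote}

Proposition \ref{prop:tori} concerns only stability, and we do not claim that those tori are isoperimetric. So it remains possible that the isoperimetric regions of every quarter pinched $3$-sphere are balls, but a proof would have to use more than the second variation.

\begin{thebibliography}{MMPR}

\bibitem[BCE]{BCE} J. L. Barbosa, M. do Carmo and J. Eschenburg, \emph{Stability of hypersurfaces of constant mean curvature in Riemannian manifolds}, Math. Z. \textbf{197} (1988), 123--138.

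\bibitem[CG]{CG} J. Cheeger and D. Gromoll, \emph{On the lower bound for the injectivity radius of $1/4$-pinched Riemannian manifolds}, J. Differential Geom. \textbf{15} (1980), 437--442.

\bibitem[DE]{DE} A. Douady and C. J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. \textbf{157} (1986), 23--48.

\bibitem[EI]{EI} A. El Soufi and S. Ilias, \emph{Majoration de la seconde valeur propre d'un op\'erateur de Schr\"odinger sur une vari\'et\'e compacte et applications}, J. Funct. Anal. \textbf{103} (1992), 294--316.

\bibitem[EM]{EM} J. M. Espinar and P. Mira, \emph{The isoperimetric problem in the Riemannian Heisenberg $3$-space}, arXiv:2611.08309.

\bibitem[Ha]{Ha} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem[He]{He} E. Heintze, \emph{Extrinsic upper bounds for $\lambda_1$}, Math. Ann. \textbf{280} (1988), 389--402.

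\bibitem[H]{H} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

\bibitem[KS]{KS} W. Klingenberg and T. Sakai, \emph{Injectivity radius estimate for $1/4$-pinched manifolds}, Arch. Math. \textbf{34} (1980), 371--376.

\bibitem[LY]{LY} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

\bibitem[MMPR]{MMPR} W. H. Meeks III, P. Mira, J. P\'erez and A. Ros, \emph{Constant mean curvature spheres in homogeneous three-spheres}, J. Differential Geom. \textbf{120} (2022), 307--343.

\bibitem[Ne]{Ne} A. Neves, \emph{New applications of min-max theory}, Proceedings of the International Congress of Mathematicians, Seoul, 2014.

\bibitem[NX]{NX} Y. Niu and S. Xu, \emph{Total squared mean curvature of immersed submanifolds in a negatively curved space}, arXiv preprint, 2021.

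\bibitem[RR]{RR} M. Ritor\'e and A. Ros, \emph{Stable constant mean curvature tori and the isoperimetric problem in three space forms}, Comment. Math. Helv. \textbf{67} (1992), 293--305.

\bibitem[R1]{R1} A. Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential Geom. \textbf{74} (2006), 69--92.

\bibitem[R2]{R2} A. Ros, \emph{Index one minimal surfaces in positively curved $3$-manifolds}, arXiv:2002.07276.

\bibitem[R3]{R3} A. Ros, \emph{The isoperimetric problem}, in: Global theory of minimal surfaces, Clay Math. Proc. \textbf{2}, Amer. Math. Soc., 2005, 175--209.

\bibitem[S]{S} R. Souam, \emph{Stable CMC and index one minimal surfaces in conformally flat manifolds}, arXiv:1306.4458.

\bibitem[TU]{TU} F. Torralbo and F. Urbano, \emph{Compact stable constant mean curvature surfaces in the Berger spheres}, arXiv:0906.1439.

\bibitem[YY]{YY} P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{7} (1980), 55--63.

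\bibitem[Z]{Z} X. Zhou, \emph{Min-max minimal hypersurface in $(M^{n+1},g)$ with $Ric>0$ and $2\leq n\leq6$}, J. Differential Geom. \textbf{100} (2015), 129--160.

\end{thebibliography}

\end{document}
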